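\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amsfonts, amsthm, amsmath, amssymb}

\newcommand\QQ{\mathbb{Q}}
\newcommand\FF{\mathbb{F}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\LL{\mathcal{L}}
\newcommand\cB{\mathcal{B}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cP{\mathcal{P}}
\newcommand\cS{\mathcal{S}}
\newcommand\ba{\mathbf{a}}
\newcommand\br{\mathbf{r}}
\newcommand\ve{\varepsilon}
\newcommand\la{\lambda}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Li}{Li}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Fermat equations and nilpotent descent}
\author{Claude}
\date{Autonomous unpublished manuscript}

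\begin{abstract}
For every $d\ge 4$ it is shown that at most $H^3(\log H)^{-3+o(1)}$ of the
equations $a_1x_1^d+a_2x_2^d+a_3x_3^d=0$ with $|a_i|\le H$ have a non-zero
integer solution. An arbitrary power of $\log H$ is saved unless all three
coefficients have unusually few prime factors. The proof is unconditional,
and uses descent along nilpotent coverings whose class grows with $H$.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge 2$ be an integer. This paper is concerned with how often the curve
\[
C_d:\quad a_1x_1^d+a_2x_2^d+a_3x_3^d=0
\]
has a rational point, as $\ba=(a_1,a_2,a_3)$ runs over $\ZZ^3$. We write
$N_d(H)$ for the number of $\ba$ with $|a_i|\le H$ and $C_d(\QQ)\ne\emptyset$.
Building on work of Serre \cite{serre90} for conics, Browning and Dietmann
\cite{bd} proved that
\[
N_d(H)\ll \frac{H^3}{(\log H)^{\psi(d)}},\qquad
\psi(d)=\frac{3}{\phi(d)}\Big(1-\frac1d\Big).
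\]
Their argument is local, and the limit of local arguments is now known.
Koymans, Paterson, Santens and Shute \cite{kpss} have an asymptotic formula
for the number of everywhere locally soluble equations, of order
\begin{equation}\label{eq:local}
\frac{H^3}{(\log H)^{3-3\alpha_d}},\qquad
\alpha_d=\frac1{\phi(d)}\sum_{u\in(\ZZ/d\ZZ)^*}\frac1{\gcd(u-1,d)}.
\end{equation}
For a prime $d$ the exponent of $\log H$ here is only $3/d$. To do better one
must show that the Hasse principle usually fails, as Dietmann and Marmon
\cite{dm} did for $d\ge6$ under the $abc$-conjecture. Our main result is
unconditional, and has an exponent which does not depend on the degree.

\begin{thm}\label{t:main}
Let $d\ge4$ and $\ve>0$. Then
\[
N_d(H)\ll_{d,\ve}\frac{H^3}{(\log H)^{3-\ve}}.
\]
\end{thm}

Thus for every $d\ge 4$ the proportion of everywhere locally soluble curves
$C_d$ that have a rational point is $O((\log H)^{-3\alpha_d+\ve})$. For
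quintics, say, the exponent $3/5$ in \eqref{eq:local} is replaced by $3-\ve$.

The number of triples of primes up to $H$ has order $H^3/(\log H)^3$. The
bound in Theorem \ref{t:main} comes entirely from coefficients which are close
to being prime, the remaining ones contributing far less. Let $\omega(b)$ be
the number of distinct primes dividing $b$.

\begin{thm}\label{t:many}
Let $d\ge4$ and $\ve,A>0$. The number of $\ba\in\ZZ^3$ with $0<|a_i|\le H$,
for which $C_d(\QQ)\ne\emptyset$ and $\omega(a_1a_2a_3)\ge\ve\log\log H$, is
\[
\ll_{d,\ve,A}\frac{H^3}{(\log H)^A}.
\]
\end{thm}

These results fall short of the expected truth, which is that $N_d(H)$ is close
to the trivial lower bound $H^2$. Any exponent larger than $3$ in Theorem
\ref{t:main} would require one to treat equations with three prime
coefficients, and about these we prove nothing.

The method also applies to the twists of a single superelliptic curve. Given a
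binary form $F\in\ZZ[x,y]$ and an integer $n\ge2$, let $\cB_F$ be the set of
non-zero integers $b$ for which
\[
F(x,y)=bz^n
\]
has a solution with $x,y$ coprime integers and $z\in\QQ^*$.

\begin{thm}\label{t:twist}
Let $F$ be irreducible over $\QQ$, of degree $d$. Assume that $d\ge6$ and
$n\ge 2$, or that $d=n\ge4$. Then for any $\ve>0$ we have
\[
\#\{b\in\cB_F:|b|\le H\}\ll_{F,n,\ve}\frac{H}{(\log H)^{1-\ve}}.
\]
Those $b$ with $\omega(b)\ge\ve\log\log H$ contribute
$O_{F,n,\ve,A}(H(\log H)^{-A})$, for any $A>0$.
\end{thm}

When $n=2$ and $d$ is even this counts the quadratic twists of a hyperelliptic
curve that have a rational point. Granville \cite{granville} conjectures that
the true order is $H^{2/d}$. A logarithmic saving for the number of quadratic
fields over which a curve gains a point, valid for all curves of genus at least
two, is obtained in the recent preprint \cite{new}.

Let us describe the proof. A solution of $F(x,y)=bz^n$ gives a Galois cocycle
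with values in a nilpotent group $\Gamma$ of class $k$, coming from the
fundamental group of $\PP^1\setminus\{F=0\}$. At a small prime $q$ this cocycle
lies in one of $O(q)$ local classes, however large $\Gamma$ may be. We let $k$
of the prime factors of $b$ vary over a product set, and compare the resulting
cocycles. Their differences are abelian classes, and reciprocity confines the
last prime to a single coset of a subgroup of very large index in a ray class
group. The index outweighs the cost of making the comparison provided that the
graded pieces of $\Gamma$ grow faster than $2^k$, which we deduce from the
Golod--Shafarevich inequality. This is the step that fails for $d\le3$.

Several of these ingredients have a history. Finite descent on curves is
studied by Stoll \cite{stoll}, and playing local conditions against the growth
of nilpotent quotients is the idea behind Kim's method \cite{kim}. Taking
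differences of cocycles over product sets of primes is due to Smith
\cite{smith}, in the setting of Selmer groups, and has been applied to cubic
twists by Koymans and Smith \cite{ks}. The filtration that we use for
non-abelian cocycles is modelled on the cube groups of Host and Kra \cite{hk}.
Our Chebotarev estimate on average follows a method of Linnik, as developed in
\cite{dk} and \cite{los}.

In \S\ref{s:reduce} the three theorems are reduced to two propositions. The
first is proved in \S\S\ref{s:descent}--\ref{s:diff} and the second in
\S\ref{s:large}.

\section{Integers with many prime factors}\label{s:reduce}

We may replace $n$ by a divisor in Theorem \ref{t:twist}, and $d$ by a divisor
in Theorems \ref{t:main} and \ref{t:many}. From now on $n$ will be a power of a
prime $\ell$, with $n\ge 2$ and
\begin{equation}\label{eq:dn}
d\ge6\quad\text{or}\quad \min(d,n)\ge4.
\end{equation}
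By the \emph{Fermat case} we mean that $F=a_1x^d+a_2y^d$, where either
$(d,n)=(6,3)$, or $d=n$ is $4$, $9$ or a prime exceeding $3$. Every integer
exceeding $3$ is a multiple of such a $d$.

Fix $\ve,A>0$, and let $\eta>0$ be small in terms of them. Implied constants may
depend on $d,n,\ve,A,\eta$, and $H$ is assumed to be large in terms of these.
Put
\[
\LL=\log\log H,\qquad t=\lceil\LL^2\rceil,\qquad
D=\exp(\sqrt{\LL}),\qquad W=(\log H)^\eta,
\]
and note that $D=W^{o(1)}$. We write $G=\Gal(\overline\QQ/\QQ)$, and $G_K$ for
the subgroup fixing a number field $K$. Ramification always refers to finite
primes.

Let $\chi$ be an irreducible Artin character of $G$. Let $K_\chi$ be the field
that it cuts out, and $\rad\chi$ the product of the primes ramified there. Let
$\chi(p)$ be its value at Frobenius, with $\chi(p)=0$ for $p\mid\rad\chi$. Given
a power $P$ of $2$ with $e^W\le P\le H$, we say that $\chi$ is
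\emph{$P$-biased} if it is not a real character of degree one, if
$[K_\chi:\QQ]\le D$, and if
\[
\Big|\sum_{p\le2P}\chi(p)\Big|>e^{-\LL^3}P.
\]

Let $F$ be irreducible of degree $d$, and let $\Delta$ be the product of the
primes dividing $\ell F(1,0)\disc(F)$. Let $L$ be the field generated by
$\mu_\ell$ and the roots of $F(x,1)$. Let $L'$ be the maximal elementary abelian
$\ell$-extension of $L$ that is unramified outside $\Delta$. We call $F$
\emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] We have $\omega(\Delta)\le\LL^{3/2}$, and $\Gal(L'/\QQ)$ can be
generated by at most $\LL^{3/2}$ elements.
\item[(A2)] At least $2t$ primes $q\le\LL^3$, not dividing $\Delta$, split
completely in $L$.
\item[(A3)] Let $P$ be as above, and let $w\ge1$ be an integer with
$\log w\le W^{-3/4}\log P$. Then no $P$-biased character factors through
$\Gal(K/\QQ)$, for any $\ell$-extension $K$ of $L$ which is Galois over $\QQ$
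and unramified outside $\Delta w$.
\end{enumerate}

\begin{prop}\label{p:box}
There is an integer $k=k(d,n,H)$, with $2\le k\le\log\LL$, that has the
following property. Let $F$ be admissible, and let $m\ne0$ be an integer with
$\omega(m)\le\LL^{3/2}$. Let $P_1,\dots,P_k\le H$ be powers of $2$ such that
\begin{equation}\label{eq:space}
W\le\log P_i\le W^{-1}\log P_k\qquad(1\le i<k).
\end{equation}
Then there are at most $e^{-t}P_1\cdots P_k$ tuples of distinct primes
$p_i\in(P_i,2P_i]$, not dividing $m\Delta$, for which
$mp_1\cdots p_k\in\cB_F$.
\end{prop}

\begin{prop}\label{p:adm}
A fixed irreducible form $F$ is admissible for all large $H$. In the Fermat
case, $F$ is irreducible and admissible for all but $O(H^2(\log H)^{-A})$ of the
pairs $(a_1,a_2)$ with $0<|a_i|\le H$.
\end{prop}

We first check that these imply the theorems. We claim that
\begin{equation}\label{eq:claim}
\#\{b\in\cB_F:|b|\le H,\ \omega(b)\ge\ve\LL\}\ll\frac{H}{(\log H)^A},
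\end{equation}
uniformly for admissible $F$. Divide the primes up to $H$ into $O(1)$ ranges
\[
I_0=\{p:\log p\le W^2\},\qquad I_j=\{p:W^{2j}<\log p\le W^{2j+2}\}\quad(j\ge1).
\]
Each satisfies $\sum_{p\in I_j}1/p\le3\eta\LL$. With $u=\lceil\ve\LL/4\rceil$,
the number of $b$ having at least $u$ prime factors in a given range is at most
\[
2H\frac{(3\eta\LL)^u}{u!}\le2H\Big(\frac{12e\eta}{\ve}\Big)^u
\ll\frac{H}{(\log H)^A},
\]
if $\eta$ is small enough. We discard these $b$. We also discard those for which
some prime $p\notin I_0$ satisfies $p^2\mid b$ or $p\mid\gcd(b,\Delta)$. By (A1)
there are $O(H\LL^{3/2}e^{-W^2})$ of them.

Any remaining $b$ has $\omega(b)\ll\LL$. Since $k=o(\LL)$ and
$\omega(b)\ge\ve\LL$, at least four ranges contain $k$ or more of its prime
factors. Two of these are $I_j$ and $I_{j'}$ with $j\ge1$ and $j'\ge j+2$. Take
distinct prime factors $p_1,\dots,p_{k-1}\in I_j$ and $p_k\in I_{j'}$, and write
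$b=mp_1\cdots p_k$. Then $p_i\nmid m\Delta$, and the powers of $2$ defined by
$P_i<p_i\le2P_i$ satisfy \eqref{eq:space}. There are at most $(2\log H)^k$
choices for the $P_i$, and then at most $2H/(P_1\cdots P_k)$ choices for $m$.
By Proposition \ref{p:box} there are at most $2H(2\log H)^ke^{-t}$ remaining
$b$. As $k\LL=o(t)$, this proves \eqref{eq:claim}.

For $\ve<1$, the Hardy--Ramanujan inequality gives
\begin{equation}\label{eq:few}
\#\{0<|b|\le H:\omega(b)<\ve\LL\}\ll H(\log H)^{-1+\ve\log(e/\ve)}.
\end{equation}
Since $\ve$ is arbitrary, Theorem \ref{t:twist} follows from \eqref{eq:claim},
\eqref{eq:few} and Proposition \ref{p:adm}.

In the Fermat case, suppose that $F$ is irreducible and $a_3\ne0$. A rational
point on $C_d$ then has $x_3\ne0$ and $(x_1,x_2)\ne(0,0)$, so that
$-a_3\in\cB_F$. Hence $O(H^3(\log H)^{-A})$ soluble equations with non-zero
coefficients have $\omega(a_3)\ge\ve\LL$. By symmetry, and on replacing $\ve$ by
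$\ve/3$, we obtain Theorem \ref{t:many}. Theorem \ref{t:main} follows on
applying \eqref{eq:few} to each coefficient, since only $O(H^2)$ triples have
$a_1a_2a_3=0$.

\section{Nilpotent descent}\label{s:descent}

Let $\Pi$ be the pro-$\ell$ group with presentation
\[
\Pi=\langle\gamma_1,\dots,\gamma_d:\
\gamma_1^n=\dots=\gamma_d^n=\gamma_1\cdots\gamma_d=1\rangle.
\]
Let $I$ be the augmentation ideal of $\FF_\ell[[\Pi]]$, and let
$\Pi_j=\Pi\cap(1+I^j)$ be the Zassenhaus filtration. Let
$\Lambda_j\subseteq I^j/I^{j+1}$ be the span of the commutators
$[y_1,[y_2,\dots,[y_{j-1},y_j]\dots]]$ with $y_i\in I/I^2$. With dimensions
taken over $\FF_\ell$, we put
\[
h_j=\dim I^j/I^{j+1},\quad \rho_j=\dim\Pi_j/\Pi_{j+1},\quad
\la_j=\dim\Lambda_j,\quad s_j=\sum_{1\le i\le j}\rho_i.
\]
By the theory of Jennings and Lazard \cite[Chapters 11 and 12]{ddms}, the sum
$\bigoplus\Pi_j/\Pi_{j+1}$ is a restricted Lie algebra generated in degree one,
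whose restricted enveloping algebra is $\bigoplus I^j/I^{j+1}$. It is spanned by
the $\ell^i$-th powers of a homogeneous basis of $\bigoplus\Lambda_j$, for
$i\ge0$. Thus
\begin{equation}\label{eq:jennings}
\rho_j\le\la_j+s_{\lfloor j/2\rfloor},\qquad
\sum_{j\ge0}h_ju^j=\prod_{j\ge1}\big(1+u^j+\dots+u^{(\ell-1)j}\big)^{\rho_j}.
\end{equation}
We also have $\la_j\le\rho_j\le h_j\le d^j$. Our first task is to find a layer
which is larger than all of the preceding layers put together.

\begin{lemma}\label{l:growth}
There is $\theta=\theta(d)>0$ such that, for any $B\ge1$, some positive integer
$k\ll B^{1-\theta}$ satisfies
\begin{equation}\label{eq:layer}
\la_k\ge1.1s_{k-1}+B.
\end{equation}
\end{lemma}

\begin{proof}
On eliminating $\gamma_d$ we obtain a presentation with $d-1$ generators and $d$
relators. Each relator has Zassenhaus degree at least $n$, because $n$ is a
power of $\ell$. The Golod--Shafarevich inequality (see \cite{ershov}) gives
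\[
\big(1-(d-1)u+du^n\big)\sum_{j\ge0}h_ju^j\ge1
\]
for any $u\in(0,1)$ at which the series converges. At $u=2/5$ the first factor
decreases with $d$ and with $n$, and it is negative for $(d,n)=(6,2)$ and
$(4,4)$. By \eqref{eq:dn} the series must diverge at $2/5$. Since
$h_{i+j}\le h_ih_j$, it follows that $h_j\ge2.5^j$ for every $j$.

Suppose that \eqref{eq:layer} fails for all $k\le K$. Then \eqref{eq:jennings}
yields
\[
s_j\le2.1s_{j-1}+s_{\lfloor j/2\rfloor}+B\qquad(1\le j\le K),
\]
and so $s_j\ll2.2^jB$ by induction. Choose $\theta\in(0,1)$ with
$d^\theta2.2^{1-\theta}\le2.25$. For $j\le K$ we have
$\rho_j\le(d^j)^\theta s_j^{1-\theta}\ll2.25^jB^{1-\theta}$. Taking $u=1/2.3$ in
\eqref{eq:jennings}, we conclude that
\[
\Big(\frac{2.5}{2.3}\Big)^K\le h_Ku^K\le\prod_{j\le K}(1-u^j)^{-\rho_j}
\le\exp\big(O(B^{1-\theta})\big).
\]
Hence $K\ll B^{1-\theta}$, as required.
\end{proof}

We now fix $k$ by applying the lemma with $B=10\log\LL$. Since $\la_1\le d$ we
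have $k\ge2$. Moreover $k\ll(\log\LL)^{1-\theta}$, so that
\begin{equation}\label{eq:size}
(100dk)^{k}=\LL^{o(1)}.
\end{equation}
Let $R=\FF_\ell[[\Pi]]/I^{k+1}$, and continue to write $I$ for the image of the
augmentation ideal. The finite $\ell$-group $\Gamma=\Pi/\Pi_{k+1}$ is a subgroup
of $1+I\subset R^*$. Both $\dim R$ and $\log\#\Gamma$ are $\LL^{o(1)}$.

Let $F$ be irreducible of degree $d$, and let $U$ be the complement of $\{F=0\}$
in $\PP^1$ over $\ZZ[1/\Delta]$. The divisor removed is finite and \'etale, and
$o=(1:0)$ is a section of $U$. We identify $\Pi$ with the largest pro-$\ell$
quotient of $\pi_1(U_{\overline\QQ},o)$ in which the loops $\gamma_i$ around the
punctures have order dividing $n$. Then $G$ acts on $\Pi$, $\Gamma$ and $R$. The
action on $I/I^2$ permutes the lines spanned by the $\gamma_i-1$ as it permutes
the roots of $F$, with the cyclotomic character as multiplier. In particular
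$G_L$ acts trivially on every $I^j/I^{j+1}$, and so acts on $R$ through an
$\ell$-group. By the specialisation theory of \cite[Expos\'e XIII]{sga}, the
action of $G$ is unramified outside $\Delta$, and the pointed $\Gamma$-covering
of $U_{\overline\QQ}$ comes from a torsor $Y\to U$ under the finite \'etale
group scheme defined by $\Gamma$.

Fix a generator $\zeta$ of $\mu_\ell$. For each prime $p\ne\ell$ fix a
decomposition group $G_p$, a Frobenius element $\varphi_p\in G_p$, and an
element $\tau_p$ of the inertia subgroup with
$\tau_p(p^{1/\ell})=\zeta p^{1/\ell}$. Cocycles $c:G\to\Gamma$ are continuous
and satisfy $c(\sigma\tau)=c(\sigma)\sigma(c(\tau))$. If $p\nmid\Delta$, then
the restriction of $c$ to inertia is a homomorphism to an $\ell$-group, and is
therefore determined by $c(\tau_p)$.

\begin{lemma}\label{l:cocycle}
To each $b\in\cB_F$ one can attach a cocycle $c_b:G\to\Gamma$ so that the
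following hold.
\begin{enumerate}
\item[(i)] If $p\nmid b\Delta$ then $c_b(\tau_p)=1$.
\item[(ii)] If $p\nmid\Delta$ and $v_p(b)=1$, then the $G$-conjugates of
$c_b(\tau_p)-1$ span $I/I^2$.
\item[(iii)] Suppose that $q\nmid\Delta$ splits completely in $L$. As $b$ runs
over the elements of $\cB_F$ prime to $q$, the element $c_b(\varphi_q)$ takes at
most $(q+1+dn)\ell^{s_{k-1}}$ values.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a solution of $F(x,y)=bz^n$ with $x,y$ coprime. Let $c_b$ represent the
fibre of $Y$ above $Q=(x:y)\in U(\QQ)$. Let $p\nmid\Delta$, and put
$e=v_p(F(x,y))$, so that $e\equiv v_p(b)\bmod n$. If $e=0$, then
$Q\in U(\ZZ_p)$. In this case the fibre is unramified, and its class in
$H^1(\QQ_p,\Gamma)$ depends only on the reduction of $Q$.

If $e>0$, then $Q$ reduces to a unique root of $F$ modulo $p$, which lifts to a
root over $\ZZ_p$. Let $u$ be a local parameter along this root, so that
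$v_p(u(Q))=e$. By Abhyankar's lemma the pro-$\ell$ fundamental group of
$\ZZ_p^{\mathrm{nr}}[[u]][1/u]$ is generated by the loop around $u=0$, and is
detected by the $\ell$-power roots of $u$. Hence $c_b(\tau_p)$ is conjugate to
$\gamma_i^{ee'}$, for some $i$ and some $e'$ prime to $\ell$. (This is
Beckmann's description \cite{beckmann} of inertia in a specialisation.) Parts
(i) and (ii) follow, since $G$ permutes the roots of $F$ transitively.

For (iii) we take $p=q$, so that $n\mid e$. If $e>0$, write
$u(Q)=\epsilon u_0^n$ with $u_0\in q\ZZ_q$, where $\epsilon$ is one of at most
$n$ representatives of $\ZZ_q^*/\ZZ_q^{*n}$. The pullback of $Y$ under
$u=\epsilon u_1^n$ extends to an \'etale torsor over $\ZZ_q[[u_1]]$, again by
Abhyankar's lemma. The local class of the fibre therefore depends only on the
root and on $\epsilon$. Altogether $c_b|_{G_q}$ lies in one of at most $q+1+dn$
classes. Within a class the possible values at $\varphi_q$ form a single orbit
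for the action $c\mapsto g^{-1}c\,\varphi_q(g)$ of $\Gamma$. The subgroup
$\Pi_k/\Pi_{k+1}$ is central and is fixed by $\varphi_q\in G_L$, so it acts
trivially. Each orbit thus has at most $\ell^{s_{k-1}}$ elements.
\end{proof}

\section{A differencing argument}\label{s:diff}

In this section we prove Proposition \ref{p:box}. By (A1) there is a set
$\Theta\subset G$, with at most $\LL^{3/2}$ elements, whose image generates
$\Gal(L'/\QQ)$. By (A2) there is a set $T$ of exactly $t$ primes $q\le\LL^3$
which split completely in $L$ and do not divide $m\Delta$.

Let $(p_1,\dots,p_k)$ be a tuple counted in the proposition, and put
$b=mp_1\cdots p_k$. We define its \emph{colour} to be the list of values
\begin{gather*}
c_b(\sigma)\quad(\sigma\in\Theta),\qquad
c_b(\tau_r)\quad(r\mid m,\ r\nmid\Delta),\\
c_b(\tau_{p_i})\quad(1\le i\le k),\qquad
c_b(\varphi_q)\quad(q\in T),
\end{gather*}
where $r$ denotes a prime. The first three kinds of entry can be chosen in at
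most $\exp(\LL^{3/2+o(1)})\le e^t$ ways. By Lemma \ref{l:cocycle}(iii) the number
of colours is at most
\begin{equation}\label{eq:colours}
\big(2e\LL^3\ell^{s_{k-1}}\big)^t.
\end{equation}
Let $\cS$ be the set of tuples of one colour, and let $\nu=100k$.

\begin{lemma}\label{l:link}
Let $X=X_1\times\dots\times X_{k-1}$, where $X_i\subset(P_i,2P_i]$ is a set of
$\nu$ integers. Let $\cP$ be the set of $p$ for which $X\times\{p\}\subseteq\cS$.
Then
\[
\frac{\#\cP}{P_k}\le e^t\ell^{-0.98t\la_k\nu^{k-1}}+e^{-\LL^3/2}.
\]
\end{lemma}

Granting this for the moment, we complete the proof of the proposition by the
box argument of Erd\H{o}s \cite{erdos}. Write $\#\cS=\beta P_1\cdots P_k$.
Choose $\nu$ integers from each $(P_i,2P_i]$ with $i<k$, and one from
$(P_k,2P_k]$, uniformly and independently. Applying H\"older's inequality in
each of the first $k-1$ coordinates, we see that all $\nu^{k-1}$ of the
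resulting tuples lie in $\cS$ with probability at least $\beta^{\nu^{k-1}}$. The
probability of a repetition within some coordinate is at most $k\nu^2e^{-W}$.
Hence
\[
\beta^{\nu^{k-1}}\le e^t\ell^{-0.98t\la_k\nu^{k-1}}+e^{-\LL^3/2}+k\nu^2e^{-W}.
\]
By \eqref{eq:size} we have $t\la_k\nu^{k-1}=\LL^{2+o(1)}$, so that the first
term dominates. Thus $\beta\le2e^t\ell^{-0.98t\la_k}$. Now \eqref{eq:layer}
gives
\[
\ell^{0.98\la_k}\ge\ell^{s_{k-1}}2^{9.8\log\LL}\ge\ell^{s_{k-1}}\LL^6.
\]
On multiplying by \eqref{eq:colours} we find that the tuples of all colours have
density at most $2(2e^2\LL^{-3})^t\le e^{-t}$, as claimed.

\begin{proof}[Proof of Lemma \ref{l:link}]
We may suppose that $\#\cP\ge2$. Then $X_1,\dots,X_{k-1},\cP,T$ are pairwise
disjoint sets of primes not dividing $m\Delta$. Let $R^X$ be the algebra of maps
$X\to R$, with $G$ acting on the values. For $p\in\cP$ define a cocycle
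$C_p:G\to(R^X)^*$ by
\[
C_p(\sigma)(\br)=c_{mr_1\cdots r_{k-1}p}(\sigma)\qquad(\br\in X).
\]
Write $g_i\in\Gamma$ for the entry $c_b(\tau_{p_i})$ of our colour. The
definition of the colour and Lemma \ref{l:cocycle}(i) give the following.
\begin{enumerate}
\item[(a)] If $\sigma\in\Theta$, or $\sigma=\tau_r$ with $r\mid m$ and
$r\nmid\Delta$, or $\sigma\in G_q$ with $q\in T$, then $C_p(\sigma)$ is a
constant map which does not depend on $p$.
\item[(b)] If $r\in X_i$, then $C_p(\tau_r)$ takes the value $g_i$ where
$r_i=r$, and the value $1$ elsewhere.
\item[(c)] $C_p(\tau_p)$ is the constant map $g_k$.
\item[(d)] $C_p(\tau_r)=1$ for every other prime $r\nmid\Delta$.
\end{enumerate}

\smallskip
\emph{Step 1: generators.} Let $\cG$ be the quotient of $G$ by the open normal
subgroup of those $\sigma\in G_L$ which act trivially on $R$ and have
$C_p(\sigma)=1$ for all $p\in\cP$. We claim that $\cG$ is generated by $\Theta$
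and the $\tau_r$ with $r\nmid\Delta$. Let $\cG'$ be the subgroup that these
generate. The image $\cG_L$ of $G_L$ is an $\ell$-group; let $\mathcal A$ be its
Frattini quotient. Since $\cG'$ surjects onto $\Gal(L/\QQ)$, the image of
$\cG'\cap\cG_L$ in $\mathcal A$ is stable under conjugation. It therefore
contains every inertia group away from $\Delta$. The quotient of $\mathcal A$ by
these inertia groups is a quotient of $\Gal(L'/L)$, onto which $\cG'\cap\cG_L$
surjects by the choice of $\Theta$. Hence $\cG'\cap\cG_L$ surjects onto
$\mathcal A$, and the claim follows from Burnside's basis theorem.

\smallskip
\emph{Step 2: passage to an abelian class.} For $e\in\{0,1,2\}$ let $J_e$ be the
span of all maps $X\to I^j$ which depend on at most $j-e$ of the coordinates, as
$j$ runs over the integers with $j\ge\max(1,e)$. These spaces are $G$-stable,
and
\[
J_0\supseteq J_1\supseteq J_2,\qquad J_eJ_f\subseteq J_{e+f}\quad(e+f\le2).
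\]
Thus $1+J_0$ is a group with normal subgroups $1+J_1$ and $1+J_2$, and
$(1+J_1)/(1+J_2)$ is the additive group $J_1/J_2$. Constant maps to $\Gamma$ lie
in $1+J_1$, and the maps in (b) lie in $1+J_0$.

Fix $p_0\in\cP$. By (a)--(d), the relations
\[
C_p(\sigma)\in1+J_0,\qquad C_p(\sigma)C_{p_0}(\sigma)^{-1}\in1+J_1
\qquad(p\in\cP)
\]
hold for each generator $\sigma$ in Step 1. The elements satisfying them form a
subgroup, so they hold for all $\sigma\in G$. We let $G$ act on the algebra
$R^X$, and on $J_1/J_2$, through the twisted action
\[
\sigma*f=C_{p_0}(\sigma)\,\sigma(f)\,C_{p_0}(\sigma)^{-1}.
\]
For $p\in\cP\setminus\{p_0\}$, the formula
\[
\kappa_p(\sigma)=C_p(\sigma)C_{p_0}(\sigma)^{-1}-1\pmod{J_2}
\]
then defines a cocycle with values in $J_1/J_2$. Let $v\in J_1/J_2$ be the class
of the constant map $g_k-1$. We have
\begin{equation}\label{eq:kappa}
\kappa_p(\tau_p)=v,\qquad \kappa_p(\tau_{p_0})=-v,\qquad
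\kappa_p|_{G_q}=0\quad(q\in T),
\end{equation}
and $\kappa_p$ vanishes on all the other generators. Hence $\kappa_p$ takes its
values in the $G$-submodule $V$ generated by $v$.

Let $M$ be the extension of $L$ cut out by $V$. It is Galois over $\QQ$, and it
is an $\ell$-extension of $L$ since $G_L$ acts unipotently. If $\sigma\in G_L$
and $f\in J_1$, then $\sigma(f)-f\in J_2$, because $\sigma-1$ maps $I^j$ into
$I^{j+1}$. Conjugation by $1+J_1$ is also trivial on $J_1/J_2$. Hence any
$\sigma\in G_L$ for which $C_{p_0}(\sigma)$ is constant acts trivially on $V$.
It follows that the primes in $T$ split completely in $M$, and that $M$ is
unramified outside $\Delta$ and $X_1\cup\dots\cup X_{k-1}$. In particular the
integer $m$, which may be very large, contributes no ramification.

\smallskip
\emph{Step 3: the size of $V$.} We will show that
\begin{equation}\label{eq:dimV}
0.99\la_k\nu^{k-1}\le\dim V\le\LL^{o(1)}.
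\end{equation}
The upper bound follows from \eqref{eq:size}. For the lower bound, take
$\br\in X$ and $\sigma_1,\dots,\sigma_k\in G$. For $i<k$ the element
$\tau_i'=\sigma_i\tau_{r_i}\sigma_i^{-1}$ acts on $R^X$, in the twisted action,
as conjugation by $\sigma_i*C_{p_0}(\tau_{r_i})$. By (b) this map equals $1$ at
the points whose $i$th coordinate is not $r_i$, and is congruent to
$\sigma_i(g_i)$ modulo $I^2$ at the others. If $y\in I$ and $f\in I^j$, then
\[
(1+y)f(1+y)^{-1}-f\equiv[y,f]\pmod{I^{j+2}}.
\]
Therefore the map
\[
(\tau_1'-1)\cdots(\tau_{k-1}'-1)\sigma_k*(g_k-1)
\]
is supported at the single point $\br$. Its value there is
$[y_1,[y_2,\dots,[y_{k-1},y_k]\dots]]$, where $y_i=\sigma_i(g_i)-1$. By Lemma
\ref{l:cocycle}(ii) these values span $\Lambda_k\subseteq I^k$. Hence $V$
contains the image of $\Lambda_k^X$.

Since $I^{k+1}=0$, the space $J_2$ is spanned by maps depending on at most $k-2$
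coordinates. It is therefore killed by the projection
\[
R^X=R\otimes\bigotimes_{i<k}\FF_\ell^{X_i}\longrightarrow
R\otimes\bigotimes_{i<k}\big(\FF_\ell^{X_i}/\text{constants}\big).
\]
The image of $\Lambda_k^X$ under this projection has dimension
$\la_k(\nu-1)^{k-1}$. As $\nu=100k$, this proves \eqref{eq:dimV}.

\smallskip
\emph{Step 4: reciprocity.} Let $\Sigma$ consist of the real place, the primes
dividing $m\Delta$, and the primes in the sets $X_i$. Then
$\#\Sigma\ll\LL^{3/2}$. Put $V^\vee=\Hom(V,\mu_\ell)$. Let $\Xi$ be the group
of classes in $H^1(\QQ,V^\vee)$ which are locally trivial at the places in
$\Sigma$ and unramified outside $\Sigma\cup T$. The Greenberg--Wiles formula
\cite[Theorem 8.7.9]{nsw} states that
\[
\frac{\#\Xi}{\#\Xi^*}=\frac{\#H^0(\QQ,V^\vee)}{\#H^0(\QQ,V)}
\prod_{r\le\infty}\frac{\#\Xi_r}{\#H^0(\QQ_r,V^\vee)},
\]
where the $\Xi_r$ are the local conditions and $\Xi^*$ is the dual Selmer group.
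The local factor is $\#V$ for $r\in T$, since such primes split completely in
$M$. It is at least $1/\#V$ for $r\in\Sigma$, and it is $1$ otherwise. Hence
\begin{equation}\label{eq:Xi}
\dim\Xi\ge(t-\#\Sigma-1)\dim V.
\end{equation}

Let $\iota:\mu_\ell\to V$ be the homomorphism with $\iota(\zeta)=v$. Let
$E\subseteq M$ be the field fixed by the stabiliser of $\iota$ in $G$. The dual
map $\iota^\vee:V^\vee\to\ZZ/\ell\ZZ$ is $G_E$-equivariant, so that each
$\xi\in\Xi$ yields a homomorphism
\[
\psi_\xi=\iota^\vee\circ\xi|_{G_E}:G_E\longrightarrow\ZZ/\ell\ZZ.
\]
Let $\Psi$ be the group of all $\psi_\xi$. If $\psi_\xi=0$, then $\xi(G_M)$ is a
$G$-submodule of $V^\vee$ annihilating $v$, and is therefore zero. Such $\xi$
lie in $H^1(\Gal(M/\QQ),V^\vee)$. A cocycle is determined by its values on
generators, so this space has dimension $O(\log[M:\QQ]\cdot\dim V)$. By
\eqref{eq:dimV} we have $\log[M:\QQ]\le\LL^{o(1)}$. It now follows from
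\eqref{eq:dimV} and \eqref{eq:Xi} that
\begin{equation}\label{eq:Psi}
\dim\Psi\ge0.99t\dim V\ge0.98t\la_k\nu^{k-1}.
\end{equation}

We claim that
\begin{equation}\label{eq:coset}
G_p\subseteq G_E\quad\text{and}\quad\psi(\varphi_p)=\psi(\varphi_{p_0})
\qquad(p\in\cP,\ \psi\in\Psi).
\end{equation}
Let $p\in\cP\setminus\{p_0\}$, and let $(p)\in H^1(\QQ_p,\mu_\ell)$ be the
Kummer class of $p$. As $V$ is unramified at $p$, the restriction of $\kappa_p$
to inertia is a $G_p$-equivariant homomorphism. By \eqref{eq:kappa} and the
choice of $\tau_p$, it is the composite of the surjective character $(p)$ with
$\iota$. Hence $\iota$ is $G_p$-equivariant, which says that $G_p\subseteq G_E$,
and the local class $\kappa_p-\iota_*(p)$ is unramified. In the same way
$G_{p_0}\subseteq G_E$, and $\kappa_p+\iota_*(p_0)$ is unramified at $p_0$.

For $\xi\in\Xi$ the local invariants of $\kappa_p\cup\xi$ sum to zero. They
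vanish on $\Sigma$ by the definition of $\Xi$, and on $T$ by \eqref{eq:kappa}.
At all other primes except $p$ and $p_0$ they vanish because both classes are
unramified. At $p$ we may replace $\kappa_p$ by $\iota_*(p)$, since $\xi$ is
unramified there. The invariant is then that of $(p)\cup\psi_\xi$, namely
$\pm\psi_\xi(\varphi_p)/\ell$, with a sign depending only on conventions.
Likewise the invariant at $p_0$ is $\mp\psi_\xi(\varphi_{p_0})/\ell$. This
proves \eqref{eq:coset}.

\smallskip
\emph{Step 5: counting primes.} Let $w$ be the product of the primes in $T$ and
in the sets $X_i$. By \eqref{eq:space} we have $\log w\le W^{-3/4}\log P_k$.
Moreover $\omega(\Delta w)\le t+O(\LL^{3/2})$. We now view the elements of
$\Psi$ as complex characters. The character $\Ind\psi_\xi$ of $G$ factors
through the extension of $M$ cut out by $\xi$. This field is Galois over $\QQ$,
is an $\ell$-extension of $L$, and is unramified outside $\Delta w$. Its degree
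is at most $[M:\QQ]\,\#V\le D$. By (A3), no irreducible constituent of
$\Ind\psi_\xi$ is $P_k$-biased.

According to \eqref{eq:coset}, every $p\in\cP$ lies below a prime of $E$ of
degree one at which each $\psi\in\Psi$ takes the value $\psi(\varphi_{p_0})$.
For $p\nmid\Delta w$, the sum of $\psi$ over all the primes of degree one above
$p$ is $(\Ind\psi)(\varphi_p)$. By orthogonality,
\[
\#\cP\le\frac1{\#\Psi}\sum_{\psi\in\Psi}
\Big|\sum_{\substack{p\le2P_k\\ p\nmid\Delta w}}(\Ind\psi)(\varphi_p)\Big|.
\]
If $\Ind\psi$ contains no real character of degree one, then the inner sum has
modulus at most
\[
D\big(e^{-\LL^3}P_k+\omega(\Delta w)\big)\le e^{-\LL^3/2}P_k.
\]
Otherwise, by Frobenius reciprocity, $\psi$ is the restriction of a real
Dirichlet character unramified outside $\Delta w$. There are at most
$2^{\omega(\Delta w)+1}$ such $\psi$, and each has an inner sum of modulus at
most $2DP_k$. Together they contribute at most $e^tP_k/\#\Psi$. The lemma now
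follows from \eqref{eq:Psi}.
\end{proof}

\section{The large sieve}\label{s:large}

It remains to prove Proposition \ref{p:adm}, the main issue being (A3). We begin
with characters which are ramified only slightly.

\begin{lemma}\label{l:small}
Any $P$-biased character $\chi$ satisfies $\log\rad\chi>W^{-1/2}\log P$.
\end{lemma}

\begin{proof}
Let $K=K_\chi\ne\QQ$, with degree $n_K$ and discriminant $d_K$, and put
$Q_K=|d_K|n_K^{n_K}$. Thorner and Zaman \cite[Theorem 1.1]{tz} prove that there
are absolute constants $c_1,c_2>0$ with the following property. If
$x\ge Q_K^{c_1}$, then the number of primes $p\le x$ with Frobenius in a
conjugacy class $\mathcal C$ of $\Gal(K/\QQ)$ is
\[
\frac{\#\mathcal C}{n_K}\big(\Li(x)-\chi_1(\mathcal C)\Li(x^{\beta_1})\big)
\Big(1+O\big(e^{-c_2\log x/\log Q_K}+e^{-\sqrt{c_2\log x/n_K}}\big)\Big).
\]
The term involving $\chi_1$ is present only if $\zeta_K$ has an exceptional zero
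$\beta_1$. In that case $\chi_1$ is a real character of degree one, by the work
of Stark \cite{stark}. We also have
\begin{equation}\label{eq:disc}
|d_K|\le(n_K\rad\chi)^{n_K},
\end{equation}
by \cite[Proposition 6]{serre81}.

Suppose that $\log\rad\chi\le W^{-1/2}\log P$. Since $n_K\le D=W^{o(1)}$ and
$\log P\ge W$, we have $\log Q_K\le W^{-1/3}\log P$. Take $x=2P$, multiply by
$\chi(\mathcal C)$ and sum over $\mathcal C$. The main terms cancel by
orthogonality, leaving $O(DP\exp(-c_2W^{1/3}))$. This is less than
$e^{-\LL^3}P$, a contradiction.
\end{proof}

For a fixed form $F$, any character arising in (A3) has $\rad\chi\le\Delta w$.
Thus (A3) holds for large $H$ by the lemma. Condition (A1) is trivial, and (A2)
follows from the Chebotarev density theorem. This proves the first part of
Proposition \ref{p:adm}.

In the Fermat case $\Delta$ may be far larger than $P$, and we have to show
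instead that biased characters are rare.

\begin{lemma}\label{l:sieve}
Let $\exp(W^{1/2})\le Y\le H^4$. For each $P$, there are at most $Y^{1/10}$
characters $\chi$ which are $P$-biased, with $\rad\chi\le Y$ and
$\Gal(K_\chi/\QQ)$ supersoluble.
\end{lemma}

\begin{proof}
Let $\cF$ be the set of these characters, which is finite by Hermite's theorem.
For $\chi\in\cF$ let $f_\chi$ be the completely multiplicative function with
$f_\chi(p)=\chi(p)$ for $p>4D^2$, and $f_\chi(p)=0$ otherwise. Note that
$|f_\chi(p)|\le\sqrt D$. For $Z\ge3$ we put
\[
S(\chi,\chi')=\sum_{j\ge1}f_\chi(j)\overline{f_{\chi'}(j)}e^{-j/Z}.
\]
With $\sigma=1+1/\log Z$ we have $e^{-j/Z}\ll Zj^{-\sigma}$, whence
\[
S(\chi,\chi)\ll Z\prod_{p>4D^2}(1-Dp^{-\sigma})^{-1}\le Z(2\log Z)^{2D}.
\]

Suppose next that $\chi\ne\chi'$. Then $\chi\overline{\chi'}$ is a character of a
supersoluble group, of degree at most $D$, with no trivial constituent.
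Supersoluble groups are monomial, so $L(s,\chi\overline{\chi'})$ is a product of
entire Hecke $L$-functions. Its conductor is $Y^{O(D^3)}$, by \eqref{eq:disc}.
Rademacher's convexity bound \cite{rademacher} therefore gives
\[
|L(s,\chi\overline{\chi'})|\le Y^{O(D^3)}(2+|s|)^{D}\qquad(\Re s\ge3/4).
\]
The Dirichlet series of $f_\chi\overline{f_{\chi'}}$ is this $L$-function
multiplied by an Euler product. In the same half-plane, the factor at $p$ in
this product has modulus at most $2^D$ if $p\le4D^2$ or
$p\mid\rad\chi\rad\chi'$. At other primes it is $\exp(O(D^2p^{-3/2}))$. The
product is thus holomorphic and bounded by $Y^{O(D^3)}$. By Mellin inversion,
moving the line of integration to $\Re s=3/4$, we obtain
\[
|S(\chi,\chi')|\le Z^{3/4}Y^{cD^3}
\]
for an absolute constant $c$.

Now take $g=\lceil8cD^3\log Y/\log P\rceil$ and $Z=(2P)^g$. Then
$Y^{cD^3}\le Z^{1/8}$ and $g\le\log H$. We may write
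\[
\Big(\sum_{p\le2P}f_\chi(p)\Big)^g=\sum_{j\le Z}\alpha(j)f_\chi(j),
\]
with coefficients independent of $\chi$ that satisfy
$\sum\alpha(j)^2\le g!\,Z$. For $\chi\in\cF$ the left side has modulus at least
$(e^{-\LL^3}/4)^gZ$. Bombieri's form of Bessel's inequality
\cite[Chapter 1]{montgomery} states that
\[
\sum_i|\langle\mathbf u,\mathbf v_i\rangle|^2\le
\|\mathbf u\|^2\max_i\sum_{i'}|\langle\mathbf v_i,\mathbf v_{i'}\rangle|
\]
in any inner product space. We apply it to the sequences $\alpha(j)e^{j/2Z}$ and
$\overline{f_\chi(j)}e^{-j/2Z}$. Since $16ge^{2\LL^3}\le e^{3\LL^3}$, the outcome
is
\[
\#\cF\ll e^{3g\LL^3}\big((2\log Z)^{2D}+Z^{-1/8}\,\#\cF\big).
\]
As $Z\ge e^{gW}$, the second term can be absorbed into the left side. Finally
$g\le1+W^{-1+o(1)}\log Y$, so that
\[
\#\cF\le\exp\big(W^{o(1)}(1+W^{-1}\log Y)\big)\le Y^{1/10}.\qedhere
\]
\end{proof}

We can now treat the Fermat case of Proposition \ref{p:adm}. Here $\Delta$ is
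the product of the primes dividing $da_1a_2$, and
$L=\QQ(\mu_d,(-a_2/a_1)^{1/d})$. We call a set of pairs $(a_1,a_2)$ negligible
if it has $O(H^2(\log H)^{-A})$ elements. By Capelli's theorem, $F$ can only be
reducible if $|a_2/a_1|$ is a $p$th power for some prime $p\mid d$. This
excludes $O(H\log H)$ pairs.

Put $L_0=\QQ(\mu_\ell)$ if $d\ne6$, and $L_0=\QQ(\sqrt{-3},\sqrt{-a_1a_2})$ if
$d=6$. Then $L/L_0$ is an $\ell$-extension of bounded degree, and
$\Gal(L_0/\QQ)$ is abelian, of exponent dividing $\ell-1$.

We begin with (A1). Let $h$ be the $\ell$-rank of the class group of $L_0$. By
Kummer theory, the Galois group of the maximal pro-$\ell$ extension of $L_0$
unramified outside $\Delta$ has $O(\omega(\Delta)+h)$ generators. The same is
true of its subgroups of bounded index, and hence of $\Gal(L'/\QQ)$. It is
therefore enough to have $\omega(a_1a_2)+h\ll\LL^{4/3}$. The pairs with
$\omega(a_1a_2)>\LL^{4/3}$ are negligible, since
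$\sum2^{\omega(a_1a_2)}\ll H^2(\log H)^2$. If $d\ne6$ then $h$ is bounded. If
$d=6$ then $h$ is the sum of the $3$-ranks of the class groups of
$\QQ(\sqrt{-a_1a_2})$ and $\QQ(\sqrt{3a_1a_2})$. Davenport and Heilbronn
\cite{dh} have shown that the $3$-torsion in the class group of a quadratic
field has bounded average order. Hence $h>2\LL^{4/3}$ for only
$O(3^{-\LL^{4/3}}H^2)$ values of the product $a_1a_2$. By Cauchy's inequality
and the mean square of the divisor function, the corresponding pairs are
negligible.

Turning to (A2), let $t_0\gg\LL^3/\log\LL$ be the number of primes $q\le\LL^3$
with $q\equiv1\bmod d$. Such a prime splits completely in $L$, and does not
divide $\Delta$, if $q\nmid a_1a_2$ and $-a_2/a_1$ is a $d$th power modulo $q$.
This holds for a proportion at least $1/(2d)$ of the pairs modulo $q$. The
product of these primes is less than $H$. By the Chinese remainder theorem and
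Markov's inequality, the proportion of pairs having fewer than $2t$ such primes
is
\[
\ll2^{2t}\Big(1-\frac1{4d}\Big)^{t_0}\le e^{-t},
\]
and these pairs are negligible.

Suppose finally that (A3) fails for some $P$, $w$, $K$ and $\chi$. The group
$\Gal(K/\QQ)$ is an extension of an abelian group of exponent dividing $\ell-1$
by a normal $\ell$-subgroup. All its chief factors are therefore cyclic, and so
it and its quotient $\Gal(K_\chi/\QQ)$ are supersoluble. Put $r=\rad\chi$. Then
$r\mid\Delta w$, so that $r\le H^3$. Lemma \ref{l:small} gives $\log r>W^{1/2}$
and $\log w\le W^{-1/4}\log r$. Hence
\[
\gcd(r,a_1a_2)\ge\frac{r}{dw}\ge r^{4/5}.
\]
A given square-free integer $e$ divides $a_1a_2$ for at most
$4H^22^{\omega(e)}/e$ pairs. Each character $\chi$ therefore accounts for
$O(H^2r^{-3/5})$ pairs. We sum over dyadic ranges for $r$, using Lemma
\ref{l:sieve}, and then over the $O(\log H)$ values of $P$. The total is
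\[
\ll H^2\exp(-W^{1/2}/2)\log H,
\]
which is negligible. This establishes Proposition \ref{p:adm}, and with it
Theorems \ref{t:main}--\ref{t:twist}.

\begin{thebibliography}{99}

\bibitem{beckmann}
S. Beckmann, On extensions of number fields obtained by specializing branched
coverings. \emph{J. reine angew. Math.} \textbf{419} (1991), 27--53.

\bibitem{bd}
T.D. Browning and R. Dietmann, Solubility of Fermat equations.
arXiv:0805.3354.

\bibitem{dh}
H. Davenport and H. Heilbronn, On the density of discriminants of cubic fields,
II. \emph{Proc. Roy. Soc. London Ser. A} \textbf{322} (1971), 405--420.

\bibitem{dm}
R. Dietmann and O. Marmon, Random Thue and Fermat equations.
\emph{Acta Arith.} \textbf{167} (2015), 189--200.

\bibitem{ddms}
J.D. Dixon, M.P.F. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$
groups}. 2nd ed., Cambridge Univ. Press, 1999.

\bibitem{dk}
W. Duke and E. Kowalski, A problem of Linnik for elliptic curves and mean-value
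estimates for automorphic representations. \emph{Invent. Math.} \textbf{139}
(2000), 1--39.

\bibitem{erdos}
P. Erd\H{o}s, On extremal problems of graphs and generalized graphs.
\emph{Israel J. Math.} \textbf{2} (1964), 183--190.

\bibitem{ershov}
M. Ershov, Golod--Shafarevich groups: a survey.
\emph{Internat. J. Algebra Comput.} \textbf{22} (2012), 1230001.

\bibitem{granville}
A. Granville, Rational and integral points on quadratic twists of a given
hyperelliptic curve. \emph{Int. Math. Res. Not.} (2007), rnm027.

\bibitem{sga}
A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}.
Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem{hk}
B. Host and B. Kra, Nonconventional ergodic averages and nilmanifolds.
\emph{Ann. of Math.} \textbf{161} (2005), 397--488.

\bibitem{kim}
M. Kim, The motivic fundamental group of $\PP^1\setminus\{0,1,\infty\}$ and the
theorem of Siegel. \emph{Invent. Math.} \textbf{161} (2005), 629--656.

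\bibitem{kpss}
P. Koymans, R. Paterson, T. Santens and A. Shute, Local solubility of
generalised Fermat equations. arXiv:2501.17619.

\bibitem{ks}
P. Koymans and A. Smith, Sums of rational cubes and the $3$-Selmer group.
Preprint, 2024.

\bibitem{los}
R.J. Lemke Oliver and A. Smith, Faithful Artin induction and the Chebotarev
density theorem. Preprint, 2024.

\bibitem{montgomery}
H.L. Montgomery, \emph{Topics in multiplicative number theory}.
Lecture Notes in Math. \textbf{227}, Springer, 1971.

\bibitem{nsw}
J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}.
2nd ed., Springer, 2008.

\bibitem{new}
\emph{Quadratic fields and new points on curves}. Preprint, arXiv:2612.34903.

\bibitem{rademacher}
H. Rademacher, On the Phragm\'en--Lindel\"of theorem and some applications.
\emph{Math. Z.} \textbf{72} (1959), 192--204.

\bibitem{serre81}
J.-P. Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev.
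\emph{Publ. Math. IH\'ES} \textbf{54} (1981), 123--201.

\bibitem{serre90}
J.-P. Serre, Sp\'ecialisation des \'el\'ements de
$\mathrm{Br}_2(\QQ(T_1,\dots,T_n))$. \emph{C. R. Acad. Sci. Paris}
\textbf{311} (1990), 397--402.

\bibitem{smith}
A. Smith, $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's
conjecture. arXiv:1702.02325.

\bibitem{stark}
H.M. Stark, Some effective cases of the Brauer--Siegel theorem.
\emph{Invent. Math.} \textbf{23} (1974), 135--152.

\bibitem{stoll}
M. Stoll, Finite descent obstructions and rational points on curves.
\emph{Algebra Number Theory} \textbf{1} (2007), 349--391.

\bibitem{tz}
J. Thorner and A. Zaman, A unified and improved Chebotarev density theorem.
\emph{Algebra Number Theory} \textbf{13} (2019), 1039--1068.

\end{thebibliography}

\end{document}
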